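\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bproof}[1]{\medskip\noindent{\bf Proof#1:}}
\newcommand{\eproof}{\hfill$\Box$\par\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\begin{document}

\title{Operators of Fourier type 2 factor through Hilbert spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every operator of Fourier type 2 between Banach spaces
factors through a Hilbert space, and that its type constant equals its
factorization norm. This settles the problem of extending Kwapie\'n's
theorem from spaces to operators. The same identity holds for the Walsh
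system, for every infinite locally compact abelian group, and for a class
of orthonormal polynomials containing the Jacobi, Hermite and Laguerre
systems. The main step is to show that a large Fourier matrix, acting on
disjointly supported vectors, imitates any given unitary matrix.
\end{abstract}

\section{Introduction and results}

Let $X$ and $Y$ be complex Banach spaces and $T:X\to Y$ a bounded linear
operator. We put $\gamma_2(T):=\inf\|R\|\,\|S\|$, where the infimum runs
over all factorizations $T=RS$ through a Hilbert space, and
$\gamma_2(T):=\infty$ if there is none. By a criterion of Lindenstrauss,
Pe\l czy\'nski and Kwapie\'n \cite{lp,kw}, see Pisier \cite[ch.~2]{pi},
one has $\gamma_2(T)\le c$ if and only if
\begin{equation}\label{crit}
\sum_{k=1}^N\Big\|\sum_{j=1}^N u_{kj}Tx_j\Big\|^2\le c^2\sum_{j=1}^N\|x_j\|^2
\end{equation}
for all $N\in\N$, all unitary matrices $(u_{kj})$ of order $N$ and all
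$x_1,\dots,x_N\in X$.

Let $\Phi=(\varphi_j)$ be an orthonormal system in some $L_2(\mu)$. By
$\tau(T,\Phi)$ we mean the least $c\in[0,\infty]$ such that
\begin{equation}\label{type}
\Big(\int\Big\|\sum_j\varphi_j\,Tx_j\Big\|^2d\mu\Big)^{1/2}
\le c\,\Big(\sum_j\|x_j\|^2\Big)^{1/2}
\end{equation}
for all finite families $(x_j)$ in $X$. If it is finite, $T$ has
{\em $\Phi$-type 2}. For the trigonometric system
$\E=(e^{ij\theta})_{j\in\Z}$ on $\T=\R/2\pi\Z$, with normalized measure,
one speaks of {\em Fourier type 2}. Parseval's identity for Hilbert
space-valued functions gives
\begin{equation}\label{easy}
\tau(T,\Phi)\le\gamma_2(T).
\end{equation}

Kwapie\'n \cite{kw} proved in 1972 that $X$ is isomorphic to a Hilbert
space if its identity has Fourier type 2. K\"onig and Nielsen
\cite[Proposition 6]{kn} obtained the same conclusion for the Jacobi
polynomials. These proofs use the hypothesis twice, once to get type 2 and
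once to get cotype 2. For operators, such an argument only factors the
{\em product} of two operators of Fourier type 2. Whether a single one
factors through a Hilbert space has remained open; see Hinrichs \cite{hi}
for the problem and Pietsch and Wenzel \cite{pw} for the background.
Hinrichs showed with random matrices that the best constants in
(\ref{crit}) and (\ref{type}), for a fixed number $N$ of vectors, are not
equivalent uniformly in $N$, both for the trigonometric and for the Walsh
system. Nevertheless the answer is positive, and no constant is lost.

\begin{theorem}\label{main}
For every operator $T$ between Banach spaces, $\tau(T,\E)=\gamma_2(T)$. In
particular, $T$ has Fourier type 2 if and only if it factors through a
Hilbert space.
\end{theorem}

Our first step has a parallel in \cite{kn}. There, sampling at the
quadrature nodes turns (\ref{type}) into inequality (\ref{crit}) for the
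orthogonal matrix of the quadrature rule. In the trigonometric case this
is the Fourier matrix
\[
F_n:=\big(n^{-1/2}e^{2\pi ist/n}\big)_{s,t=0}^{n-1}.
\]
As in the proofs of Propositions 4 and 7 of \cite{kn}, we then test on
disjointly supported functions, for which vector-valued norms can be
computed exactly. The new fact is that such tests recover {\em all}
unitary matrices from the $F_n$. Call a family of vectors in $\ell_2^n$
{\em disjoint} if their supports are pairwise disjoint.

\begin{theorem}\label{univ}
Let $(u_{kj})$ be a unitary matrix of order $N$ and $\varepsilon>0$. Then
there are $n\in\N$ and two disjoint families $(f_j)_{j=1}^N$ and
$(g_k)_{k=1}^N$ of unit vectors in $\ell_2^n$ such that
\begin{equation}\label{imit}
\Big\|F_nf_j-\sum_{k=1}^Nu_{kj}g_k\Big\|_2\le\varepsilon,\qquad j=1,\dots,N.
\end{equation}
\end{theorem}

Here $n$ is very much larger than $N$, so there is no conflict with
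\cite{hi}. The proof passes through nilpotent groups. Any two unitary
matrices can be modelled approximately by the two generators of a
nilpotent group. These generators, in turn, can be written as shears of a
lattice, each of which is diagonalized by a partial Fourier transform.

We next extend the result of K\"onig and Nielsen on Jacobi type to
operators, and to more general weights. Let $\mu$ be a positive measure on
$\R$ with infinite support and finite moments. Its orthonormal polynomials
satisfy a recurrence
\begin{equation}\label{rec}
tp_n(t)=a_{n+1}p_{n+1}(t)+b_np_n(t)+a_np_{n-1}(t),\qquad a_n>0,\ b_n\in\R.
\end{equation}

\begin{theorem}\label{poly}
Assume that $a_{n+1}/a_n\to1$ and $(b_{n+1}-b_n)/a_n\to0$. Then
$\tau(T,(p_n))=\gamma_2(T)$ for every operator $T$.
\end{theorem}

The assumption holds for all Jacobi weights, where $a_n\to1/2$ and
$b_n\to0$. By Rakhmanov's theorem \cite{ra}, these limits are the same for
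every measure on $[-1,1]$ whose density is positive almost everywhere. The
assumption also holds in the Hermite case, $a_n=\sqrt{n/2}$, $b_n=0$, and
in the Laguerre case, $a_n=\sqrt{n(n+\alpha)}$, $b_n=2n+\alpha+1$.

For a locally compact abelian group $G$, let
$\F_G:L_2(G)\to L_2(\widehat G)$ be the unitary Fourier transform. Let
$\tau(T,G)$ be the norm of $\F_G\otimes T$ as a map from
$L_2(G)\otimes X\subset L_2(G;X)$ to $L_2(\widehat G;Y)$. Thus
$\tau(T,\Z)=\tau(T,\E)$. The dependence of such norms on the group is
studied in Andersson \cite{an} and in the survey \cite{gk}. Hinrichs and
Pi\~neiro \cite{hp} showed that Fourier type 2 implies type 2 with respect
to every $G$. Park \cite{pa} proved $\tau(T,G)\le\tau(T,\T)$, with equality
if $G$ is not of bounded order. That restriction, which excludes the Walsh
system, can be removed.

\begin{theorem}\label{group}
Let $G$ be any infinite locally compact abelian group. Then
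$\tau(T,G)=\gamma_2(T)$ for every operator $T$. In particular, the
operators of Walsh type 2, the operators of Fourier type 2 and the
operators factoring through a Hilbert space are the same, with equal norms.
\end{theorem}

Theorem \ref{univ} also has a consequence for scalar matrices. The Schur
multiplier norm $\|M\|_{\rm S}$ of $M=(m_{kj})_{k,j=1}^N$ is the norm of
the map $(v_{kj})\mapsto(m_{kj}v_{kj})$ on the operators on $\ell_2^N$. If
rows and columns of $M$ may be repeated, this norm can be found by testing
on Fourier matrices alone.

\begin{proposition}\label{schur}
One has
\[
\|M\|_{\rm S}=\sup\Big\|\Big(m_{k(s)j(t)}\,n^{-1/2}e^{2\pi ist/n}\Big)_{s,t=0}^{n-1}
:\ell_2^n\to\ell_2^n\Big\|,
\]
the supremum being over all $n\in\N$ and all maps
$k(\cdot),j(\cdot):\{0,\dots,n-1\}\to\{1,\dots,N\}$.
\end{proposition}

\section{Unitary matrices inside Fourier matrices}

The proof of Theorem \ref{univ} needs two lemmas. Let $U(N)$ be the
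unitary group of $\C^N$, with the distance given by the operator norm, and
fix $A_1,A_2\in U(N)$. A {\em model} for $(A_1,A_2)$ consists of a finite
non-empty set $\Omega$, two permutations $\sigma_1,\sigma_2$ of $\Omega$
which generate a 2-group, and a map $\varphi:\Omega\to U(N)$. Its
{\em error} is
\[
E:=\frac1{2|\Omega|}\sum_{i=1}^2\sum_{\omega\in\Omega}
\|\varphi(\sigma_i\omega)-\varphi(\omega)A_i\|.
\]
Lubotzky and Shalom \cite{ls} showed that the representations with finite
image are dense in the unitary dual of a free group. The first lemma is a
statement of this kind for 2-groups. Its proof repairs a fixed share of
the remaining defects at each step, a device reminiscent of Vaidman's
scheme for non-local measurements \cite{va}.

\begin{lemma}\label{model}
Any $A_1,A_2\in U(N)$ have models of arbitrarily small error.
\end{lemma}

\bproof{} Suppose that the infimum $\delta$ of the errors is positive.
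Cover $U(N)$ by finitely many, say $R$, sets of diameter $\le\delta/4$.
Take any model, with error $E\ge\delta$, and define its defects by
\[
D_i(\omega):=\varphi(\omega)A_i\varphi(\sigma_i\omega)^{-1}\in U(N).
\]
Then $E$ is the mean of the numbers $\|D_i(\omega)-I\|\in[0,2]$. Hence
$\|D_i(\omega)-I\|\ge\delta/2$ for a proportion at least $\delta/4$ of the
pairs $(i,\omega)$. So there are $B\in U(N)$ and a set $P$ of pairs, of
proportion at least $\delta/(4R)$, with
\begin{equation}\label{gain}
\|D_i(\omega)-I\|\ge\delta/2,\qquad\|D_i(\omega)-B\|\le\delta/4
\qquad\mbox{for }(i,\omega)\in P.
\end{equation}
Put $\chi_i(\omega):=1$ for $(i,\omega)\in P$ and $\chi_i(\omega):=0$
otherwise. Let $m$ be a power of 2. On $\Omega':=\Omega\times\Z_m$ define
\[
\sigma_i'(\omega,l):=(\sigma_i\omega,\,l+\chi_i(\omega)),\qquad
\varphi'(\omega,l):=B^l\varphi(\omega),\qquad l=0,\dots,m-1.
\]
The group generated by the permutations $\sigma_i'$ maps onto the group
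generated by the $\sigma_i$, and the kernel embeds in $\Z_m^{\Omega}$. It
is therefore a 2-group, and we have a new model. For $l<m-1$,
\begin{align*}
\|\varphi'(\sigma_i'(\omega,l))-\varphi'(\omega,l)A_i\|
&=\|B^{\chi_i(\omega)}\varphi(\sigma_i\omega)-\varphi(\omega)A_i\|\\
&=\|B^{\chi_i(\omega)}-D_i(\omega)\|,
\end{align*}
while for $l=m-1$ the left side is at most 2. By (\ref{gain}), the new
error is at most
\[
E-\frac{\delta^2}{16R}+\frac2m.
\]
This is less than $\delta$ if $E$ is close to $\delta$ and $m$ is large, a
contradiction.
\eproof

The second lemma places a nilpotent group in a product of two lattices.
The cosets of one generator become arithmetic progressions within rows,
and those of the other become arithmetic progressions within columns. The
point is that the step depends only on the row, respectively the column.

\begin{lemma}\label{shear}
Let $\Gamma$ be the free nilpotent group of class $r\ge1$ on two
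generators $\rho_1,\rho_2$. There are $d\in\N$, an injection
$\iota:\Gamma\to\Z^d\times\Z^d$ and maps $\alpha,\beta:\Z^d\to\Z^d$ such
that the shears
\begin{equation}\label{shears}
S_1(\xi,\eta):=(\xi,\eta+\alpha(\xi)),\qquad
S_2(\xi,\eta):=(\xi+\beta(\eta),\eta)
\end{equation}
satisfy $\iota(z\rho_i)=S_i\iota(z)$ for $z\in\Gamma$ and $i=1,2$.
\end{lemma}

\bproof{} Consider formal power series $z=\sum_wc_w(z)\,w$ with rational
coefficients in two non-commuting letters $a,b$. Here $w$ runs over all
words, and $|w|$ is the length of $w$. By the theorem of Magnus
\cite[ch.~5]{mks}, the series $1+a$ and $1+b$, taken modulo words of
length $>r$, freely generate a free nilpotent group of class $r$. The
substitution $a\mapsto e^a-1$, $b\mapsto e^b-1$ is an automorphism of the
truncated algebra. So we may take $\rho_1=e^a$ and $\rho_2=e^b$. An
element of $\Gamma$ has constant term 1 and is determined by its
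coefficients $c_w$, $1\le|w|\le r$.

We need two properties of these coefficients. First, $|w|!\,c_w$ is an
integer. This holds for $e^{\pm a},e^{\pm b}$, and it passes to products
because binomial coefficients are integers. Hence all $r!\,c_w$,
$|w|\le r$, are integer-valued on $\Gamma$. Second, for a word
$w=w_1\cdots w_l$ with $l<r$,
\begin{equation}\label{shuffle}
c_b\,c_w=\sum_{i=0}^lc_{w_1\cdots w_i\,b\,w_{i+1}\cdots w_l}\qquad\mbox{on }\Gamma.
\end{equation}
This is a special case of Ree's shuffle relations \cite{re}. To verify it,
let $\partial$ be the derivation of the untruncated algebra with
$\partial a=0$, $\partial b=1$. The identity $\partial z=c_b(z)z$ holds
for $z=e^{\pm a},e^{\pm b}$. It passes to products, since $c_b$ is
additive on them. Comparing coefficients of $w$ gives (\ref{shuffle}).

Let $\xi(z)$ be the vector of all numbers $r!\,c_w(z)$ with $|w|\le r$ for
which $w=b$ or $w$ ends in $ab$. Define $\eta(z)$ in the same way with $a$
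and $b$ interchanged, and let $\iota:=(\xi,\eta)$.

We claim that $c_w(z)$ is determined by $\xi(z)$ whenever $|w|\le r$ and
$w$ ends in $b$. Write $w=w'b^q$, where $q\ge1$ and $w'$ is empty or ends
in $a$, and use induction on $q$. For $q=1$, $r!\,c_w$ is a coordinate of
$\xi$. For $q\ge2$, apply (\ref{shuffle}) to the word $w'b^{q-1}$. The
last $q$ insertions of $b$ produce $w$. Each of the others produces a word
$w''b^{q-1}$ with $w''$ ending in $a$. Thus
\[
q\,c_w=c_b\,c_{w'b^{q-1}}-\sum c_{w''b^{q-1}},
\]
and the induction hypothesis proves the claim. By symmetry, $\eta(z)$
determines the coefficients of all words ending in $a$. Hence $\iota$ is
injective.

Multiplication by $e^a$ from the right does not change the coefficients of
words ending in $b$. So $\xi(z\rho_1)=\xi(z)$. The words which index
$\eta$ have the form $w'a$, with $w'$ empty or ending in $b$, and for them
\[
c_{w'a}(ze^a)=c_{w'a}(z)+c_{w'}(z).
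\]
By the claim, the integer vector $\eta(z\rho_1)-\eta(z)$ depends only on
$\xi(z)$. Call it $\alpha(\xi(z))$, and put $\alpha:=0$ outside
$\xi(\Gamma)$. The map $\beta$ is obtained symmetrically.
\eproof

\bproof{ of Theorem \ref{univ}} We may assume $N\ge2$. Let $(e_j)$ be the
standard basis of $\C^N$ and $(h_k)$ the orthonormal basis with
\begin{equation}\label{bases}
e_j=\sum_{k=1}^Nu_{kj}h_k.
\end{equation}
Put $\lambda_j:=e^{2\pi ij/N}$ and define $A_1,A_2\in U(N)$ by
$A_1e_j=\lambda_je_j$ and $A_2h_k=\lambda_kh_k$. Let $\delta>0$.

(a) {\em Passage to a nilpotent group.} By Lemma \ref{model} there is a
model $(\Omega,\sigma_1,\sigma_2,\varphi)$ of error $E\le\delta$. A finite
2-group is nilpotent, of class $\le r$ say. Hence the group $\Gamma$ of
Lemma \ref{shear} acts on $\Omega$ from the right with
$\omega\rho_i=\sigma_i\omega$. Nilpotent groups are amenable, so there is
a finite non-empty $\Lambda\subset\Gamma$ with
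$|\Lambda\rho_i^{-1}\bigtriangleup\Lambda|\le\delta|\Lambda|$ for $i=1,2$.
Let $\Delta:=\Omega\times\{1,\dots,N\}$ and define
$V:\C^N\to\ell_2(\Delta\times\Gamma)$ by
\[
(Vv)(\omega,l,z):=(|\Omega|\,|\Lambda|)^{-1/2}\,1_\Lambda(z)\,
\langle\varphi(\omega z)v,e_l\rangle.
\]
Since $\varphi$ has unitary values, $V$ is an isometry. Let
$(R_if)(\omega,l,z):=f(\omega,l,z\rho_i)$. For a unit vector $v$,
\begin{align*}
\|R_iVv-VA_iv\|_2^2
&=\frac1{|\Omega||\Lambda|}\sum_{\omega,z}
\big\|1_\Lambda(z\rho_i)\varphi(\sigma_i(\omega z))v
-1_\Lambda(z)\varphi(\omega z)A_iv\big\|^2\\
&\le\delta+\frac1{|\Omega|}\sum_\omega
\|\varphi(\sigma_i\omega)-\varphi(\omega)A_i\|^2\ \le\ \delta+4E\ \le\ 5\delta.
\end{align*}
Here the term $\delta$ accounts for
$z\in\Lambda\rho_i^{-1}\bigtriangleup\Lambda$. For the other $z$ we used
that $\omega\mapsto\omega z$ permutes $\Omega$.

(b) {\em Passage to a cyclic group.} Number the elements of $\Delta$ and
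append this number, as one more coordinate, to both $\xi$ and $\eta$ in
Lemma \ref{shear}. We let the shears ignore and preserve the new
coordinates, and write $d$ again for the new dimension. This identifies
$\Delta\times\Gamma$ with a subset of $\Z^d\times\Z^d$ which is invariant
under $S_1^{\pm1}$ and $S_2^{\pm1}$. Extending functions by zero, we have
$R_if=f\circ S_i$, and therefore
\begin{equation}\label{inter}
\|(Vv)\circ S_i-VA_iv\|_2\le\sqrt{5\delta}\,\|v\|,\qquad v\in\C^N,\ i=1,2.
\end{equation}

All functions $Vv$ are supported in one finite set $Z$. Choose
$Q=\{-L,\dots,L\}^d$ such that $Q\times Q$ contains $Z$, $S_1^{-1}Z$ and
$S_2^{-1}Z$. Take distinct primes $n_1,\dots,n_{2d}>2L$ and put
\[
G_1:=\Z_{n_1}\times\dots\times\Z_{n_d},\qquad
G_2:=\Z_{n_{d+1}}\times\dots\times\Z_{n_{2d}}.
\]
The quotient maps $\pi_i:\Z^d\to G_i$ are injective on $Q$. Put
$\bar\alpha(\pi_1\xi):=\pi_2\alpha(\xi)$ and
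$\bar\beta(\pi_2\eta):=\pi_1\beta(\eta)$ for $\xi,\eta\in Q$, and let
$\bar\alpha,\bar\beta$ vanish elsewhere. By (\ref{shears}) they define
permutations $\bar S_i$ of $G_1\times G_2$. With
$\pi:=\pi_1\times\pi_2$ we have $\bar S_i\pi=\pi S_i$ on $Q\times Q$, and
hence $\bar S_i^{-1}\pi=\pi S_i^{-1}$ on $Z$. So we may transport all
functions in (\ref{inter}) by $\pi$. We obtain an isometry
$V:\C^N\to\ell_2(G_1\times G_2)$ which satisfies (\ref{inter}) with
$\bar S_i$ in place of $S_i$.

(c) {\em Diagonalization.} Consider the unitary partial Fourier transforms
\[
W_1:=I\otimes\F_{G_2}^{-1},\qquad W_2:=\F_{G_1}\otimes I
\]
on $\ell_2(G_1\times G_2)$, each $G_i$ being identified with its dual. For
fixed $\xi$, the map $\bar S_1$ is a translation in $\eta$. For fixed
$\eta$, the map $\bar S_2$ is a translation in $\xi$. Hence there are
unimodular functions $m_1,m_2$ with
\[
W_i(f\circ\bar S_i)=m_i\cdot W_if\qquad\mbox{for all }f.
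\]
By the Chinese remainder theorem, $G_1\times G_2$ is cyclic of order
$n:=n_1\cdots n_{2d}$. Thus $W_2W_1^{-1}=\F_{G_1}\otimes\F_{G_2}$ is the
matrix $F_n$, after a suitable numbering of its rows and columns.

The unit vectors $f_j':=W_1Ve_j$ and $g_k':=W_2Vh_k$ satisfy, by
(\ref{bases}),
\begin{equation}\label{exact}
F_nf_j'=\sum_{k=1}^Nu_{kj}g_k',
\end{equation}
and, by (\ref{inter}),
\[
\|(m_1-\lambda_j)f_j'\|_2\le\sqrt{5\delta},\qquad
\|(m_2-\lambda_k)g_k'\|_2\le\sqrt{5\delta}.
\]
The $\lambda_j$ have mutual distances $\ge4/N$, so the sets
$\{|m_1-\lambda_j|<2/N\}$ are pairwise disjoint. The part of $f_j'$
outside the $j$-th set has norm at most $\delta':=N\sqrt{5\delta}/2$.
Assume $\delta'<1$, and let $f_j$ be the normalized restriction of $f_j'$
to that set. Then $(f_j)$ is disjoint and $\|f_j-f_j'\|_2\le2\delta'$.
Define $g_k$ likewise, using $m_2$. By (\ref{exact}), the left side of
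(\ref{imit}) is at most $2\delta'(1+\sqrt N)$. This is $\le\varepsilon$
for small $\delta$.
\eproof

\section{Factorization of Fourier type 2 operators}

\bproof{ of Theorem \ref{main}} In view of (\ref{easy}), it suffices to
prove (\ref{crit}) with $c:=\tau(T,\E)$, assumed finite.

We first discretize. A Marcinkiewicz--Zygmund inequality, as used in
\cite{kn}, would do this up to a constant factor. The standard device of
repeating the coefficients avoids the loss. Let $y_0,\dots,y_{n-1}\in X$
and $P(\theta):=\sum_{t=0}^{n-1}e^{it\theta}y_t$. The coefficients of
\[
P(\theta)\cdot m^{-1/2}\sum_{l=0}^{m-1}e^{iln\theta}
\]
are the vectors $m^{-1/2}y_t$, each taken $m$ times. With the Fej\'er
kernel $K_m(\theta):=m^{-1}|\sum_{l=0}^{m-1}e^{il\theta}|^2$, inequality
(\ref{type}) gives
\[
\int_\T\|TP(\theta)\|^2K_m(n\theta)\,\frac{d\theta}{2\pi}\le c^2\sum_t\|y_t\|^2.
\]
As $m\to\infty$, the left side tends to
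$n^{-1}\sum_{s=0}^{n-1}\|TP(2\pi s/n)\|^2$. Hence
\begin{equation}\label{disc}
\|F_n\otimes T:\ell_2^n(X)\to\ell_2^n(Y)\|\le c\qquad\mbox{for all }n\in\N.
\end{equation}

Now let $(u_{kj})$ be unitary, $x_1,\dots,x_N\in X$ and $\varepsilon>0$.
Choose $n$, $(f_j)$ and $(g_k)$ by Theorem \ref{univ}. We use in turn the
disjointness of $(g_k)$, (\ref{imit}), (\ref{disc}) and the disjointness
of $(f_j)$:
\begin{align*}
\Big(\sum_k\Big\|\sum_ju_{kj}Tx_j\Big\|^2\Big)^{1/2}
&=\Big\|\sum_j\Big(\sum_ku_{kj}g_k\Big)\otimes Tx_j\Big\|_{\ell_2^n(Y)}\\
&\le\Big\|\sum_jF_nf_j\otimes Tx_j\Big\|_{\ell_2^n(Y)}+\varepsilon\sum_j\|Tx_j\|\\
&\le c\,\Big\|\sum_jf_j\otimes x_j\Big\|_{\ell_2^n(X)}+\varepsilon\sum_j\|Tx_j\|\\
&=c\,\Big(\sum_j\|x_j\|^2\Big)^{1/2}+\varepsilon\sum_j\|Tx_j\|.
\end{align*}
Letting $\varepsilon\to0$ gives (\ref{crit}).
\eproof

\bproof{ of Proposition \ref{schur}} By the Grothendieck--Haagerup
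theorem, $\|M\|_{\rm S}$ is the infimum of $\max_k\|v_k\|\max_j\|w_j\|$
over all representations $m_{kj}=\langle v_k,w_j\rangle$ in Hilbert
spaces. So repeating or deleting rows and columns does not increase this
norm. Since $\|F_n\|=1$, the supremum is at most $\|M\|_{\rm S}$.

Conversely, every contraction on $\ell_2^N$ is a convex combination of
unitaries. Hence $\|M\|_{\rm S}=\|(m_{kj}u_{kj})\|$ for some unitary
$(u_{kj})$. Apply Theorem \ref{univ} to it. Choose the two maps such that
$j(t)=j$ on the support of $f_j$ and $k(s)=k$ on the support of $g_k$, and
let $M'$ be the resulting matrix of order $n$. Then
\[
\langle M'f_j,g_k\rangle=m_{kj}\langle F_nf_j,g_k\rangle,\qquad
|\langle F_nf_j,g_k\rangle-u_{kj}|\le\varepsilon.
\]
Both families are orthonormal, so
$\|M'\|\ge\|M\|_{\rm S}-\varepsilon N\max|m_{kj}|$.
\eproof

\section{Orthogonal polynomials and groups}

Theorems \ref{poly} and \ref{group} will be reduced to Theorem \ref{main}
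by one lemma. It says that a system which almost satisfies the Tchebychev
recurrence on long stretches cannot have a smaller type constant than
$\E$. Comparison with that recurrence is a classical tool for orthogonal
polynomials, cf. Nevai \cite{ne}.

\begin{lemma}\label{flat}
For $\nu\in\N$, let $\Phi_\nu=(q_{\nu,j})_{|j|\le\nu}$ be an orthonormal
system in $L_2(\mu_\nu)$ and $t_\nu$ a real $\mu_\nu$-measurable function.
Assume that for every fixed $j\in\Z$
\begin{equation}\label{tcheb}
\big\|t_\nu q_{\nu,j}-\tfrac12(q_{\nu,j+1}+q_{\nu,j-1})\big\|_2\to0
\qquad(\nu\to\infty).
\end{equation}
Then $\tau(T,\E)\le\sup_\nu\tau(T,\Phi_\nu)$ for every operator $T$.
\end{lemma}

\bproof{} Define contractions $J_\nu:L_2(\T)\to L_2(\mu_\nu)$ by mapping
$e^{ij\theta}$ to $q_{\nu,j}$ for $|j|\le\nu$, and to 0 otherwise. Then
$\|J_\nu h\|_2\to\|h\|_2$ for all $h$. We first show that
\begin{equation}\label{calc}
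\|\psi(t_\nu)J_\nu h-J_\nu(\psi(\cos\theta)h)\|_2\to0
\qquad\mbox{for }\psi\in C_0(\R),\ h\in L_2(\T).
\end{equation}
The functions $\psi$ for which this holds for all $h$ form a closed
subalgebra of $C_0(\R)$. By the Stone--Weierstrass theorem it suffices to
consider $\psi(t)=(t\pm i)^{-1}$. By density we may take
$h=(\cos\theta\pm i)h_0$ with a trigonometric polynomial $h_0$. The
function in (\ref{calc}) is then
\[
(t_\nu\pm i)^{-1}\big(J_\nu(\cos\theta\cdot h_0)-t_\nu J_\nu h_0\big),
\]
which tends to 0 by (\ref{tcheb}). This proves (\ref{calc}).

Let $c:=\sup_\nu\tau(T,\Phi_\nu)<\infty$. After multiplication by an
exponential, any $X$-valued trigonometric polynomial has the form
$P(\theta)=\sum_{s=0}^{n-1}e^{is\theta}y_s$. Put $C:=\sum_s\|Ty_s\|$ and
let $\varepsilon>0$. Choose $m\in\N$ and a scalar polynomial $h$ with
frequencies in $\{0,\dots,m-1\}$ such that
\[
\|h\|_2=1,\qquad\|h-h_+\|_2\le\varepsilon,\qquad\mbox{where }h_+:=h1_{[0,\pi]}.
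\]
Such an $h$ is obtained by approximating $\sqrt2\,1_{[0,\pi]}$,
normalizing and shifting the frequencies. The functions $e^{ism\theta}h$
have disjoint spectra. So (\ref{type}) for $\Phi_\nu$, followed by the
replacement of $h$ by $h_+$, gives
\begin{equation}\label{packet}
\Big\|\sum_sJ_\nu(e^{ism\theta}h_+)\otimes Ty_s\Big\|_{L_2(\mu_\nu;Y)}
\le c\,\Big(\sum_s\|y_s\|^2\Big)^{1/2}+C\varepsilon.
\end{equation}

Take $\psi_s\in C_0(\R)$ with $\psi_s(\cos\theta)=e^{ism\theta}$ for
$0\le\theta\le\pi$, and let $\psi(t):=\|\sum_s\psi_s(t)Ty_s\|$. Then
$\psi\in C_0(\R)$. By (\ref{calc}) for the $\psi_s$, the left side of
(\ref{packet}) equals $\|\psi(t_\nu)J_\nu h_+\|_2+o(1)$. By (\ref{calc})
for $\psi$, it therefore converges to
\[
\|\psi(\cos\theta)h_+\|_2=\big\|\,\|TP(m\theta)\|\,h_+\big\|_2
\ge\big\|\,\|TP(m\theta)\|\,h\big\|_2-C\varepsilon.
\]
The function $\|TP(m\theta)\|^2$ has its spectrum in $m\Z$, while $|h|^2$
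has mean 1 and spectrum in $(-m,m)$. Hence the last norm is
$\|TP\|_{L_2(\T;Y)}$. Altogether
\[
\|TP\|_{L_2(\T;Y)}\le c\,\Big(\sum_s\|y_s\|^2\Big)^{1/2}+2C\varepsilon,
\]
and $\varepsilon$ was arbitrary.
\eproof

\bproof{ of Theorem \ref{poly}} Put $q_{\nu,j}:=p_{\nu+j}$ and
$t_\nu(t):=(t-b_\nu)/(2a_\nu)$. For fixed $j$, the assumption gives
$a_{\nu+j}/a_\nu\to1$ and $(b_{\nu+j}-b_\nu)/a_\nu\to0$. Thus (\ref{rec})
implies (\ref{tcheb}). By Theorem \ref{main}, Lemma \ref{flat} and
(\ref{easy}),
\[
\gamma_2(T)=\tau(T,\E)\le\tau(T,(p_n))\le\gamma_2(T).
\]
\eproof

For groups of bounded order we apply Lemma \ref{flat} to Krawtchouk
polynomials. Using symmetric functions to get from a product of finite
groups to a continuous transform is an idea known from Beckner \cite{be}.
The reductions in part (b) of the next proof are standard, cf.
\cite{an,gk}.

\bproof{ of Theorem \ref{group}} Plancherel's theorem gives
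$\tau(T,G)\le\gamma_2(T)$. We prove the converse.

(a) Let $G$ be discrete. Then $\tau(T,G)$ is the type constant of the
system of characters of the compact group $\widehat G$. By Theorem
\ref{main} it suffices to show $\tau(T,\E)\le\tau(T,G)$.

A character $\chi$ of order $m$ is uniformly distributed on the $m$-th
roots of unity, or on the unit circle if $m=\infty$. Suppose that $G$
contains elements of infinite or of arbitrarily large order. Then we apply
(\ref{type}) to $1,\chi,\dots,\chi^{n-1}$ with $m\ge n$, and obtain the
assertion either at once or as a limit of Riemann sums.

Otherwise $G$ has bounded order and, by Pr\"ufer's theorem, is a direct
sum of cyclic groups. Being infinite, it contains $\Z_\ell^{2\nu}$ for
some fixed prime $\ell$ and all $\nu$. Let $\chi_1,\dots,\chi_{2\nu}$ be
a basis of this subgroup, and put
\[
\zeta_i:=(\ell-1)^{-1/2}(\chi_i+\chi_i^2+\dots+\chi_i^{\ell-1}).
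\]
The sum in parentheses takes only the values $\ell-1$ and $-1$. Hence
$\zeta_i$ is real and $\zeta_i^2=1+\kappa\zeta_i$ with
$\kappa:=(\ell-2)/\sqrt{\ell-1}$. The functions
\[
P_k:=\binom{2\nu}{k}^{-1/2}\sum_{|A|=k}\ \prod_{i\in A}\zeta_i,
\qquad k=0,\dots,2\nu,
\]
where $A\subset\{1,\dots,2\nu\}$, are $L_2$-normalized sums of pairwise
disjoint sets of characters. They are therefore orthonormal, and
$\tau(T,(P_k))\le\tau(T,G)$. Multiplying out, one finds for $0<k<2\nu$
\[
\Big(\sum_i\zeta_i\Big)P_k
=\sqrt{(k+1)(2\nu-k)}\,P_{k+1}+\kappa kP_k+\sqrt{k(2\nu-k+1)}\,P_{k-1}.
\]
So (\ref{tcheb}) holds with $q_{\nu,j}:=P_{\nu+j}$ and
$t_\nu:=(\sum_i\zeta_i-\kappa\nu)/(2\nu)$. Lemma \ref{flat} gives the
assertion.

(b) In general $G\cong\R^d\times G_0$, where $G_0$ has a compact open
subgroup $K$, see \cite[24.30]{hr}. There are three cases.

If $d\ge1$, write $G=\R\times G'$, with the Fourier kernel
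$e^{-2\pi it\xi}$ on $\R$. Test on $\sum_s1_{[s,s+1)}\otimes h\otimes y_s$,
where $h$ is a unit vector in $L_2(G')$. Since
$\sum_{l\in\Z}|\widehat{1_{[0,1)}}(\xi+l)|^2=1$, this gives
$\tau(T,G)\ge\tau(T,\E)=\gamma_2(T)$.

If $d=0$ and $G$ is not compact, then $G/K$ is discrete and infinite.
Testing on functions which are constant on the cosets of $K$ gives
$\tau(T,G)\ge\tau(T,G/K)$, and (a) applies.

If $G$ is compact, then $\widehat G$ is discrete and infinite. The map
$\F_{\widehat G}\otimes T^*$ is the transpose of $\F_G\otimes T$, and
$L_2(G)\otimes X$ is norming for $L_2(G)\otimes X^*$. Hence, by (a),
\[
\tau(T,G)\ge\tau(T^*,\widehat G)=\gamma_2(T^*)=\gamma_2(T).
\]
\eproof

\noindent{\bf Remarks.}

(1). For the Walsh system and the polynomials of Theorem \ref{poly}, the
identity $\tau(T,\Phi)=\gamma_2(T)$ also holds over the reals. Complexify
$X$ and $Y$ with
\[
\|x+iy\|^2:=\frac1\pi\int_0^{2\pi}\|x\cos\theta-y\sin\theta\|^2d\theta.
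\]
These norms extend the given ones. Since $\Phi$ is real, integration over
$\theta$ shows that the complexified operator has the same type constant.
Thus (\ref{crit}) holds with $c=\tau(T,\Phi)$ for all real orthogonal
matrices, which is the criterion in the real case.

(2). Equality in (\ref{easy}) does not hold for all complete orthonormal
systems. The identity of $\ell_p$, $2<p<\infty$, has type 2 with respect to
the Haar system, because $\ell_p$ is 2-smooth; see the discussion in
\cite{kn}.

\end{document}
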